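\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\mM{\mathfrak{M}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\1{{\bf 1}}
\def\dist{{\rm dist}}
\def\sgn{{\rm sgn}}
\def\supp{{\rm supp}\,}
\newcommand{\st}[1]{\langle \xi,#1\rangle}

\begin{document}

\title{Essential self-adjointness and spectrum \\
of the infinite Dyson model for all $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The infinite Dyson model is a system of Brownian particles with
logarithmic repulsion, reversible with respect to the
${\rm Sine}_\beta$ point process. Katori and Tanemura proved the Markov
property in the determinantal case $\beta=2$ and raised the problem of
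uniqueness of Markov extensions. We prove for every $\beta>0$ that the
generator is essentially self-adjoint on polynomial functions. Hence all
equilibrium solutions of the martingale problem are Markovian and have the
same law. We then determine the generator up to unitary equivalence:
on the orthogonal complement of the constants its spectrum is purely
absolutely continuous, fills a half-line, and has infinite multiplicity.
We also find the energy--momentum spectrum, and we express the dynamical
density correlation as an integral over the Thoma simplex. This extends the
Haldane--Ha formula for the Calogero--Sutherland model from rational to all
positive couplings.

\vskip 0.3cm
\noindent{\bf Keywords} \,
Dyson model $\cdot$ ${\rm Sine}_\beta$ process $\cdot$ Markov uniqueness
$\cdot$ Absolutely continuous spectrum $\cdot$ Jack polynomials $\cdot$
Dunkl operators

\vskip 0.3cm
\noindent{\bf Mathematics Subject Classification (2020)} \,
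60B20, 60J46, 47B25, 33C52, 82C22
\end{abstract}

\section{Introduction}

We write $\mM$ for the set of locally finite configurations
$\xi=\sum_j\delta_{x_j}$ on $\R$, with the vague topology, and put
$\st{f}=\sum_j f(x_j)$. The algebra generated by the constants and the
functions $\st{f}$, $f\in C_c^\infty(\R)$, is denoted by $\wp$. Its elements
are called {\it polynomial functions}. Fix $\beta>0$ and let $\mu$ be the law
of the ${\rm Sine}_\beta$ process \cite{VV09,KS09}, of intensity $1/2\pi$.
The pre-Dirichlet form
\begin{equation}
\cE(F,G)=\frac12\int_{\mM}\mu(d\xi)\sum_j
\overline{\frac{\partial F}{\partial x_j}}\,
\frac{\partial G}{\partial x_j},\qquad F,G\in\wp,
\label{form}
\end{equation}
corresponds formally to the Dyson model with infinitely many particles,
$$
dX_j(t)=dB_j(t)+\frac\beta2\lim_{L\to\infty}
\sum_{k\ne j,\ |X_k(t)-X_j(t)|\le L}\frac{dt}{X_j(t)-X_k(t)}.
$$

Equilibrium dynamics of this kind were constructed from Dirichlet forms by
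Spohn \cite{Spo87} and Osada \cite{Osa96,Osa12}. For $\beta=2$ there is also
the determinantal process with the extended sine kernel. Katori and Tanemura
\cite{KT11} proved that it is Markovian and that its form extends
(\ref{form}). In their Remark 2 they asked whether such an extension is
unique. Osada and Tanemura \cite{OT16} later proved the strong Markov property
and identified the process with Osada's diffusion. Kawamoto, Osada and
Tanemura \cite{KOT21} showed that the upper and lower Dirichlet forms
coincide. Tsai \cite{Tsa16} solved the stochastic differential equations for
$\beta\ge1$, and Suzuki \cite{Suz23} proved a curvature bound for all
$\beta>0$. Assiotis and Li \cite{AL26} studied limits of finite systems from
general initial data. The uniqueness results in these works concern particular
extensions of (\ref{form}), or solutions in particular classes of paths. To
our knowledge, it has remained open even for $\beta=2$ whether the generator
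on $\wp$ has only one self-adjoint extension.

Once the generator is determined, one wants to know its spectrum. For
$\beta=2$ there is a description by free fermions \cite{Spo87}, and ergodicity
\cite{OO23} and the absence of a spectral gap \cite{Suz25} have been proved.
For general $\beta$ the generator is the thermodynamic limit of the
Calogero--Sutherland Hamiltonian, whose levels in finite volume are explicit
\cite{Sut72}. These levels do not decide the spectral type of the limit. When
$\beta$ is rational, a formula for the dynamical density correlation was
conjectured by Haldane and derived by Ha \cite{Ha94} and by Lesage, Pasquier
and Serban \cite{LPS95}. It is an integral whose dimension depends on the
numerator and the denominator of $\beta/2$, so it has no evident meaning for
irrational $\beta$.

In this paper we answer these questions for every $\beta>0$. We prove essential
self-adjointness on $\wp$ (Theorem \ref{thm:unique}), determine the spectrum
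and its type (Theorem \ref{thm:spec}), and compute the dynamical density
correlation (Theorem \ref{thm:corr}). The proofs use $N$ particles on a circle
of length $2\pi N$ and rest on three observations.
\begin{enumerate}
\item On polynomial functions of bounded total frequency, the generator is
bounded uniformly in $N$. The closure of this space of functions remains
invariant when $N\to\infty$.
\item The generator lifts to vector fields. There the position of the marked
particle has a conserved velocity, which is a Dunkl operator. This forces
absolute continuity wherever the velocity is nonzero, and the eigenvalues show
that it can vanish only at half-integer total momentum.
\item The spectral weights of the density are degenerate $z$-measures on
partitions multiplied by an explicit factor. These measures have a limit on
the Thoma simplex whether or not $\beta$ is rational.
\end{enumerate}

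\noindent{\bf Remark 1.} \quad
Several tools are taken from earlier work. Jack norms were used to bound
moments of circular ensembles by Jiang and Matsumoto \cite{JM15}. The spectral
weights at finite $N$ are those of \cite{Ha94,LPS95}. The Dunkl operator is
Heckman's \cite{Hec91}, and the product formula (\ref{product}) is a finite-$N$
form of a formula of Nazarov and Sklyanin \cite{NS13}. The passage from a
conserved velocity to a $1/t$ bound is the usual argument for time operators
\cite{Miy01}. The convergence in varying Hilbert spaces is that of Kuwae and
Shioya \cite{KuS03}.
\vskip 0.3cm

Section 2 contains the definitions and the theorems. Section 3 collects
estimates that are uniform in the number of particles. The theorems are proved
in Section 4, except for Lemma \ref{lem:long} on diagrams with long columns,
which is proved in Section 5.

\section{Preliminaries and Main Results}

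\subsection{Finite particle systems}

Put $\theta=\beta/2$ and $\alpha=1/\theta$. For
$x_1,\dots,x_N\in[-\pi N,\pi N)$ let $z_j=e^{ix_j/N}$, and let $\mu_N$ be the
probability measure with density proportional to
$\prod_{j<k}|z_j-z_k|^\beta$. We identify $(x_j)$ with its $2\pi N$-periodic
extension and thus regard $\mu_N$ as a measure on $\mM$. Inner products are
antilinear in the first variable. They are written $(\cdot,\cdot)$ in
$L^2(\mu)$ and $(\cdot,\cdot)_N$ in $L^2(\mu_N)$. We use two facts about $\mu$.

\vskip 2mm
\noindent{\bf (S.I)} $\mu_N\to\mu$ weakly as $N\to\infty$ \cite{KS09,Nak14}.

\noindent{\bf (S.II)} $\mu$ has a trivial tail $\sigma$-field \cite{AS26}, and
is therefore mixing under translations.
\vskip 2mm

\noindent The second fact is needed only for Theorem \ref{thm:spec}.

Let $\cS$ be the Schwartz space, $\hat f(q)=\int f(x)e^{-iqx}dx$, and
$p_n=\sum_{j=1}^Nz_j^n$. By Poisson summation, under $\mu_N$,
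\begin{equation}
\st{f}=\frac1{2\pi N}\sum_{n\in\Z}\hat f(n/N)\,p_n,\qquad f\in\cS.
\label{poisson}
\end{equation}
Define $\wp_\cS$ as $\wp$, with test functions in $\cS$. Let $\wp_R$ be the
span of $1$ and of the products $\st{f_1}\cdots\st{f_m}$ with $f_i\in\cS$,
$\supp\hat f_i\subset[-\rho_i,\rho_i]$ and $\sum_i\rho_i<R$. We put
$\wp_\infty=\bigcup_R\wp_R$.

With $d_j=z_j\partial/\partial z_j$ and $g_{jk}=(z_j+z_k)/(z_j-z_k)$, set
$$
H_N=\frac1{2N^2}\Big\{\sum_jd_j^2+\theta\sum_{j<k}g_{jk}(d_j-d_k)\Big\},
\qquad Q_N=\frac1N\sum_jd_j .
$$
Then $-H_N$ generates the Dyson model on the circle, and $(F,H_NG)_N$ equals
$\frac12\sum_{j=1}^N\int\overline{\partial_jF}\,\partial_jG\,d\mu_N$, where
$\partial_j=\partial/\partial x_j$.

We recall some facts on Jack polynomials; see \cite[VI.10]{Mac95} and
\cite[Ch.~12]{For10}. They are indexed by signatures
$\kappa=(\kappa_1\ge\dots\ge\kappa_N)\in\Z^N$. The symmetric Laurent polynomial
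$P_\kappa$ is the symmetrized monomial $z^\kappa$ plus lower terms in the
dominance order. The $P_\kappa$ form an orthogonal basis of $L^2(\mu_N)$ and
are eigenfunctions of $Q_N$ and $H_N$, with eigenvalues
\begin{equation}
q_\kappa=\frac1N\sum_j\kappa_j,\qquad
E_\kappa=\frac12\sum_j\{k_j^2-(k_j^0)^2\}.
\label{eigen}
\end{equation}
Here $k_j^0=\theta(N+1-2j)/2N$ and $k_j=k_j^0+\kappa_j/N$.
We call $|\kappa|=\sum_j|\kappa_j|$ the {\it degree} of $z^\kappa$. The space
$V_n$ of symmetric Laurent polynomials of degree at most $n$ is spanned by the
$P_\kappa$ with $|\kappa|\le n$. By (\ref{poisson}) and (\ref{eigen}),
\begin{equation}
\wp_R\subset V_{RN},\qquad
|Q_N|\le R,\quad 0\le H_N\le\Lambda_R\equiv\tfrac12(R^2+\theta R)
\quad\mbox{on } V_{RN}.
\label{bernstein}
\end{equation}

For a partition $\lambda$, let $\lambda'_j$ be its column lengths and
$c(i,j)=(j-1)-\theta(i-1)$ the content of the box $(i,j)$. The Jack symmetric
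functions are orthogonal for the inner product $(\cdot,\cdot)_\theta$ in which
$p_1,p_2,\dots$ are independent complex Gaussians with $\E|p_n|^2=n/\theta$.
Moreover
\begin{equation}
\|P_\lambda\|_N^2=\cN_N(\lambda)\|P_\lambda\|_\theta^2,\qquad
\cN_N(\lambda)=\prod_{(i,j)\in\lambda}
\Big(1+\frac{\theta-1}{\theta(N-i)+j}\Big),
\label{norm}
\end{equation}
if $\lambda_1'\le N$, and $\cN_N(\lambda)=0$ otherwise. The formulas for the
norm of $P_\lambda$ and for its coefficient of $p_n$ give, for $|\lambda|=n$,
\begin{equation}
M_n(\lambda)\equiv
\frac{(p_n,P_\lambda)_\theta^2}{\|p_n\|_\theta^2\|P_\lambda\|_\theta^2}
=\frac{n\theta}{h(\lambda)}
\prod_{(i,j)\in\lambda\setminus\{(1,1)\}}c(i,j)^2 .
\label{Mn}
\end{equation}
Here $h(\lambda)$ is the product over all boxes of
$({\rm arm}+\theta\,{\rm leg}+1)({\rm arm}+\theta\,{\rm leg}+\theta)$.
By Parseval's identity $M_n$ is a probability measure.

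\subsection{A measure on the Thoma simplex}

The Thoma simplex $\Omega$ consists of the pairs $\omega=(a,b)$ of
nonincreasing nonnegative sequences with
$\gamma\equiv1-\sum_ia_i-\sum_jb_j\ge0$. It is compact in the product topology.
To a partition $\lambda$ of $n$ we attach $\omega_\lambda\in\Omega$ as follows:
$na_i$ is the number of boxes with $c\ge0$ in row $i$, and $nb_j$ is the number
of boxes with $c<0$ in column $j$.

The measure (\ref{Mn}) is the limit, as $z=\bar z'\to0$, of the $z$-measures
with Jack parameter $\theta$ \cite{Ker00,BO05}. Hence $(M_n)$ is a coherent
system on the Young graph with Jack multiplicities. By the theorem of Kerov,
Okounkov and Olshanski \cite{KOO98} (see also \cite{BO05}), the images of $M_n$
under $\lambda\mapsto\omega_\lambda$ converge weakly to a probability measure
$M$ on $\Omega$, and
$$
M_n(\lambda)=\frac{n!}{\prod({\rm arm}+\theta\,{\rm leg}+1)}
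\int_\Omega P_\lambda(\omega)M(d\omega).
$$
Here $P_\lambda(\omega)$ is the specialization $p_1=1$,
$p_k=\sum a_i^k+(-\theta)^{k-1}\sum b_j^k$ for $k\ge2$. For a single column
this reads
\begin{equation}
\int_\Omega e_n(\omega)M(d\omega)=\frac{\theta^{n-1}}n,\qquad
\sum_{n\ge0}e_n(\omega)t^n
=e^{\gamma t}\frac{\prod_i(1+a_it)}{\prod_j(1-\theta b_jt)^{\alpha}} .
\label{column}
\end{equation}
Transposition of diagrams in (\ref{Mn}) shows that replacing $\theta$ by
$1/\theta$ exchanges $a$ and $b$ under $M$.

For $q>0$ and $\omega\in\Omega$ we define
\begin{align*}
E(q,\omega)&=\frac{\theta q}2+\frac{q^2}2
\Big(\sum_ia_i^2-\theta\sum_jb_j^2\Big),\\
W(q,\omega)&=\1(qb_1<1)\,e^{(1-\alpha)\gamma q}
\prod_i(1+\alpha qa_i)^{\theta-1}\prod_j(1-qb_j)^{\alpha-1}.
\end{align*}
Both are continuous on $\{qb_1<1\}$. Indeed, after $\gamma$ is eliminated,
$\log W$ is a linear function of $q$ plus a sum of terms that are quadratically
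small in $a_i$ and $b_j$.

\subsection{Main results}

Throughout, $\beta>0$ is arbitrary. Our first theorem settles the uniqueness
problem.

\begin{thm}\label{thm:unique}
{\rm (i)} For each $F\in\wp$ there is a unique $H_0F\in L^2(\mu)$ with
$(G,H_0F)=\cE(G,F)$ for all $G\in\wp$. The operator $H_0$ with domain $\wp$ is
essentially self-adjoint. We denote its closure by $H$.

\noindent{\rm (ii)} $T_t=e^{-tH}$ is a Markov semigroup. The stationary Dyson
models on the circle converge, in finite dimensional distributions, to the
$\mu$-reversible Markov process with semigroup $T_t$.

\noindent{\rm (iii)} Let $\Xi$ be a progressively measurable $\mM$-valued
process such that each $\Xi(t)$ has law $\mu$ and
$F(\Xi(t))+\int_0^tH_0F(\Xi(s))ds$ is a martingale for every $F\in\wp$. Then
$\Xi$ is Markovian with semigroup $T_t$.
\end{thm}

Let $Q$ be the self-adjoint generator of spatial translations, so that
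$QF=-i\sum_j\partial F/\partial x_j$. It commutes with $H$. With $\{q\}$ the
fractional part of $q$, put $E_*(q)=\frac\theta2\{q\}(1-\{q\})$.

\begin{thm}\label{thm:spec}
{\rm (i)} On the orthogonal complement of the constants, $H$ has purely
absolutely continuous spectrum.

\noindent{\rm (ii)} On that subspace, $H$ is unitarily equivalent to
multiplication by $E$ on $L^2((0,\infty),dE;\ell^2)$.

\noindent{\rm (iii)} The joint spectrum of $(Q,H)$ is
$\{(q,E)\in\R^2:E\ge E_*(q)\}$.
\end{thm}

In particular the dynamics is mixing in time and has no spectral gap. The last
theorem gives the spectral measure of the density.

\begin{thm}\label{thm:corr}
For $f\in\cS$, the joint spectral measure of $(Q,H)$ in the vector
$\st{f}-\hat f(0)/2\pi$ is the image of
$$
\frac{|q|}{4\pi^2\theta}\,|\hat f(q)|^2\,W(|q|,\omega)\,dq\,M(d\omega)
$$
under $(q,\omega)\mapsto(q,E(|q|,\omega))$. Thus, for real $f,g\in\cS$ and
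$t\ge0$, the process of Theorem \ref{thm:unique} satisfies
$$
{\rm Cov}\big(\langle\Xi(0),f\rangle,\langle\Xi(t),g\rangle\big)
=\frac1{4\pi^2}\int_\R\overline{\hat f(q)}\,\hat g(q)\,S(|q|,t)\,dq,
$$
where
\begin{equation}
S(q,t)=\frac q\theta\int_\Omega W(q,\omega)\,e^{-tE(q,\omega)}M(d\omega).
\label{S}
\end{equation}
\end{thm}

\noindent{\bf Remark 2.} \quad
If $\theta=p/r$ with $p,r\in\N$, the box $(r+1,p+1)$ has content zero. Then $M$
is carried by $\{a_{r+1}=b_{p+1}=0\}$, and (\ref{S}) is an integral over $r$
quasiparticles and $p$ quasiholes, as in \cite{Ha94,LPS95}. For $\beta=2$, $M$
is uniform on the segment $a_1+b_1=1$ and $S(q,0)=\min(q,1)$, as it must be for
the sine kernel. Our theorems concern the bulk in equilibrium. We do not treat
the Airy and Bessel processes of \cite{KT11}, or individual initial
configurations.

\section{Estimates for finite particle systems}

Constants $C$ may depend on $\beta$ and on fixed data such as $R$ or $F$, but
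never on $N$. We put $[f]=\sup_x(1+x^2)|f(x)|$.

\subsection{Linear statistics}

\begin{lem}\label{lem:moment}
{\rm (i)} Let $u=N^{-1}\sum_{1\le n\le\varepsilon N}c_np_n$ with $|c_n|\le1$.
If $m\in\N$ and $2m\varepsilon\le1$, then
$\|u\|_{L^{2m}(\mu_N)}\le C\sqrt m\,\varepsilon$.

\noindent{\rm (ii)} Under $\mu_N$ and $\mu$ we have
$\|\xi([0,1])\|_{L^{2m}}\le Cm$. Hence $\|\st{f}\|_{L^r}\le C_r[f]$ for every
$r<\infty$.

\noindent{\rm (iii)} If $F\in\wp_\cS$ and $r<\infty$, then
$\|F\|_{L^r(\mu_N)}\to\|F\|_{L^r(\mu)}$. The spaces $\wp$ and $\wp_\infty$ are
dense in $L^2(\mu)$.
\end{lem}

\noindent{\it Proof.}
If $|\lambda|\le N/2$, each factor in (\ref{norm}) is at most $1+2/N$, so
$\cN_N(\lambda)\le e$. Expanding $u^m$ in Jack functions gives
$$
\|u^m\|_N^2\le e\|u^m\|_\theta^2=e\,m!\,\|u\|_\theta^{2m}
\le e\,m!\,(\varepsilon^2/\theta)^m,
$$
which is (i).

Fix $f_1\in\cS$ with $f_1\ge\1_{[0,1]}$ and
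$\supp\hat f_1\subset[-\frac12,\frac12]$, and put $f=f_1(\cdot/m)$. Then
$\xi([0,1])\le\st{f}$. By (\ref{poisson}) and (i) with $\varepsilon=1/2m$, the
right side has mean $O(m)$ and fluctuation $O(\sqrt m)$ in $L^{2m}(\mu_N)$. The
bound passes to $\mu$ by (S.I). Translation invariance and Minkowski's
inequality complete the proof of (ii).

The convergence in (iii) follows for $F\in\wp$ from (S.I) and uniform
integrability, and then for $F\in\wp_\cS$ from (ii). By (ii), any finite family
of statistics $\st{f}$, $f\in C_c^\infty$, has an exponential moment.
Polynomials in these statistics are therefore dense in $L^2$ of their joint
law. Thus $\wp$ is dense, and so is $\wp_\infty$ by (ii). \qed
\vskip 3mm

Let $f^N$ be the $2\pi N$-periodization of $f$. For $F_i=\st{f_i}$ the product
rule gives
\begin{equation}
H_N\prod_iF_i=\sum_i(H_NF_i)\prod_{l\ne i}F_l
-\sum_{i<j}\st{f_i'\,(f_j^N)'}\prod_{l\ne i,j}F_l .
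\label{leibniz}
\end{equation}
Since $[f'(g^N)'-f'g']\to0$ for $f,g\in\cS$, Lemma \ref{lem:moment} also shows
that
\begin{equation}
(G,H_NF)_N\to\cE(G,F),\qquad F,G\in\wp_\cS .
\label{formconv}
\end{equation}

\begin{lem}\label{lem:invariant}
Let $r<\infty$.

\noindent{\rm (i)} For $F\in\wp_R$ and $\delta>0$ there is $G\in\wp_R$ with
$\limsup_N\|H_NF-G\|_{L^r(\mu_N)}\le\delta$.

\noindent{\rm (ii)} There is a continuous seminorm $|\cdot|_r$ on $\cS$ with
$\|H_N\st{f}\|_{L^r(\mu_N)}\le|f|_r$ for all $N$ and all $f$ with
$\hat f\in C_c^\infty$.
\end{lem}

\noindent{\it Proof.}
A direct calculation gives, for $n\ge1$,
$$
2N^2H_Np_n=\{n^2+\theta n(N-n)\}p_n+\theta n\sum_{l=1}^{n-1}p_lp_{n-l},
$$
and the conjugate formula for $p_{-n}$. Suppose
$\supp\hat f\subset[-\rho,\rho]$. Choose a smooth $\chi$ with $0\le\chi\le1$,
equal to $1$ on $[0,\rho]$ and to $0$ beyond $\rho+1$, whose derivatives are
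bounded independently of $\rho$. Put
$$
U(x)=\frac1N\sum_{n\ge1}\chi(n/N)\,e^{-inx/N}p_n .
$$
Comparison of the coefficients in (\ref{poisson}) yields
\begin{equation}
H_N\st{f}=\frac{\theta-1}2\st{f''}
+\frac\theta{2\pi}\int_\R f'(x)\,{\rm Im}\big\{U(x)+U(x)^2\big\}\,dx .
\label{quadratic}
\end{equation}

Define $U_\varepsilon$ by replacing $\chi$ with
$\chi_\varepsilon(q)=\chi(q)\psi(q/\varepsilon)$, where $0\le\psi\le1$ is
smooth, vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. Then
$U_\varepsilon(x)=\st{k_\varepsilon(\cdot-x)}$, where
$\hat k_\varepsilon=2\pi\chi_\varepsilon$ does not depend on $N$. For small
$\varepsilon$, Lemma \ref{lem:moment} (i) gives
$\|U(x)-U_\varepsilon(x)\|_{L^{2r}}\le C\varepsilon$. Fixing one such
$\varepsilon$ and using Lemma \ref{lem:moment} (ii), we also get
$\|U(x)\|_{L^{2r}}\le C(1+\rho)$. Hence
$$
\|H_N\st{f}\|_{L^r(\mu_N)}\le C(1+\rho)^2([f']+[f'']),
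$$
with $C$ independent of $\rho$ and $f$. We obtain (ii) by summing this bound
over a partition of unity applied to $\hat f$, formed by the integer translates
of one smooth function.

Replacing $U$ by $U_\varepsilon$ changes (\ref{quadratic}) by $O(\varepsilon)$
in $L^r(\mu_N)$. Now $\int f'U_\varepsilon\,dx$ is a linear statistic with
frequencies in $[-\rho,\rho]$. Also
$\int f'U_\varepsilon^2\,dx=\sum_{y,y'\in\xi}\Phi(y,y')$ with
$$
\hat\Phi(q,q')=4\pi^2i\,(q+q')\hat f(q+q')\,
\chi_\varepsilon(q)\chi_\varepsilon(q').
$$
This function is smooth and supported in $\{q,q'>0,\ q+q'\le\rho\}$. Using a
fine partition of unity and Fourier series, we approximate it in $C^\infty$ by
finite sums of products $\hat f_1(q)\hat f_2(q')$, each supported in a small
square that meets this set. For any $\rho'>\rho$, it follows that
$\int f'U_\varepsilon^2\,dx$ is approximated by elements of $\wp_{\rho'}$ in
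$L^r(\mu_N)$, uniformly in $N$. The terms with $\overline{U_\varepsilon}$ are
treated in the same way.

This proves (i) for linear statistics. The general case follows from
(\ref{leibniz}) and H\"older's inequality, because $f_i'f_j'$ has frequencies in
$[-\rho_i-\rho_j,\rho_i+\rho_j]$. \qed

\subsection{Eigenvalues}

Let $\lambda^+$ and $\lambda^-$ be the partitions formed by the positive parts
and by the absolute values of the negative parts of a signature $\kappa$. In
each row of $\lambda^\pm$ count the boxes with $c\ge0$, and in each column count
the boxes with $c<0$. Dividing by $N$, we get finite families of numbers
$A\ge0$ and $B\in[0,1]$, respectively. They satisfy
\begin{equation}
\sum A+\sum B=|\kappa|/N,\qquad q_\kappa=\sum\pm A+\sum\pm B,
\label{AB}
\end{equation}
where the sign is that of the diagram. Put
$$
J(\kappa)=\sum_j\{\varphi_4(k_j)-\varphi_4(k_j^0)\},\qquad
\varphi_4(k)=k^2(k^2-\theta^2/4).
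$$

\begin{lem}\label{lem:boxes}
Uniformly for $|\kappa|\le RN$,
\begin{align}
&E_\kappa=\frac12\sum A(\theta+A)+\frac\theta2\sum B(1-B)+O(1/N)
\ \ge\ E_*(q_\kappa)-C/N,
\label{energy}\\
&\dist(q_\kappa,\tfrac12\Z)^2\le CJ(\kappa)+C'/N .
\label{half}
\end{align}
\end{lem}

\noindent{\it Proof.}
Let $\varphi$ be smooth and even, with $\varphi(\theta/2)=0$. Adding one box at
a time, we find
$$
\sum_j\{\varphi(k_j)-\varphi(k_j^0)\}
=\frac1N\sum_\pm\sum_{(i,j)\in\lambda^\pm}
\varphi'\Big(\frac\theta2+\frac{c(i,j)}N\Big)+O(1/N).
$$
In a row, the nonnegative contents start in $[0,1)$ and increase by $1$. In a
column, the negative contents start in $[-\theta,0)$ and decrease by $\theta$.
The corresponding Riemann sums have errors $O(A/N)$ and $O(B/N)$. Therefore the
right side equals
\begin{equation}
\sum\varphi(\theta/2+A)-\alpha\sum\varphi(\theta/2-\theta B)+O(1/N).
\label{riemann}
\end{equation}

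Taking $\varphi(k)=\frac12(k^2-\theta^2/4)$ gives the equality in
(\ref{energy}). The inequality follows from (\ref{AB}). Indeed, $E_*$ is a
concave increasing function of $\dist(q,\Z)$ that vanishes at $0$, and so it is
even and subadditive.

Taking $\varphi=\varphi_4$ gives
$$
\sum A+\sum B(1-B)(1-2B)^2\le CJ(\kappa)+C'/N .
$$
On $[0,1]$ we have $\dist(B,\frac12\Z)^2\le CB\cdot B(1-B)(1-2B)^2$. By
(\ref{AB}), $\dist(q_\kappa,\frac12\Z)\le\sum A+\sum\dist(B,\frac12\Z)$, and
the Cauchy--Schwarz inequality gives (\ref{half}). \qed

\subsection{Vector fields}

A {\it vector field} is a family $u=(u_j)_{j=1}^N$ of functions of
$(z_1,\dots,z_N)$ that is equivariant under permutations. Its norm is given by
$\|u\|^2=\sum_j\int|u_j|^2d\mu_N$. We write $zu=(z_ju_j)$ and $xu=(x_ju_j)$.
For symmetric $F$ let $\iota F=(F,\dots,F)$. Then $\iota^*u=\sum_ju_j$, and
$\Sigma=\iota\iota^*$ has norm $N$. On vector fields with Laurent polynomial
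components define
\begin{align*}
(Du)_j&=d_ju_j+\frac\theta2\sum_{k\ne j}g_{jk}(u_j-u_k),\\
(\vec H_Nu)_j&=H_Nu_j-\frac\theta{N^2}\sum_{k\ne j}
\frac{z_jz_k}{(z_j-z_k)^2}(u_j-u_k).
\end{align*}
Note that $D\iota F=-iN\nabla F$, where $\nabla F=(\partial_jF)$.

The following facts are standard \cite{Hec91,Opd95,Sch08}. Both operators are
symmetric and do not raise the degree. Up to an additive constant,
$2N^2\vec H_N$ is the sum of the squares of the commuting Cherednik operators,
and it commutes with permutations of the variables. The operator $D$ differs
from a Cherednik operator by a linear combination of transpositions. Hence
\begin{equation}
[\vec H_N,D]=[\vec H_N,\Sigma]=0,\qquad \vec H_N\iota=\iota H_N .
\label{commute}
\end{equation}

Writing $z_ju_j-z_ku_k=z_j(u_j-u_k)+(z_j-z_k)u_k$ in the definitions, we obtain
\begin{align}
[D,z]&=(1-\theta)z+\frac\theta2(z\Sigma+\Sigma z),
\label{Dz}\\
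z^{-1}\vec H_Nz&=\vec H_N+\frac1N\cV,\qquad
\cV=\frac1N\Big(D+\frac\theta2\Sigma+\frac{1-\theta}2\Big).
\label{Hz}
\end{align}
By (\ref{commute}), the velocity $\cV$ commutes with $\vec H_N$.

\begin{lem}\label{lem:dunkl}
{\rm (i)} On vector fields of degree at most $RN$, we have
$\|D\|\le(R+\theta)N$.

\noindent{\rm (ii)} $N^{-4}\iota^*D^4\iota P_\kappa=I(\kappa)P_\kappa$, where
$I(\kappa)=J(\kappa)+O(1/N)$ uniformly for $|\kappa|\le RN$.
\end{lem}

\noindent{\it Proof.}
Order monomials lexicographically. The highest monomial $z^\kappa$ occurring in
a vector field $u$ has a signature $\kappa$ as its exponent, by equivariance.
Let $y\in\mathbb{C}^N$ be the vector of its coefficients in $u_1,\dots,u_N$.
For $j<k$ expand $g_{jk}=1+2\sum_{m\ge1}(z_k/z_j)^m$. We see that $Du$ has no
monomial above $z^\kappa$, and that its coefficient vector at $z^\kappa$ is
$L_\kappa y$, where
$$
(L_\kappa)_{jk}=Nk_j\,\delta_{jk}+\frac\theta2\,\sgn(j-k).
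$$
Every eigenvalue of the symmetric operator $D$ in (i) is thus an eigenvalue of
some $L_\kappa$ with $|\kappa|\le RN$. Since $\|L_\kappa\|\le(R+\theta)N$, this
proves (i).

It also follows that $\iota^*D^4\iota$ is triangular in the orthogonal basis
$(P_\kappa)$. Being symmetric, it is diagonal, with entries
$\1^{\sf T}L_\kappa^4\1$, where $\1=(1,\dots,1)^{\sf T}$. Put
$m(k)=\1^{\sf T}(Nk-L_\kappa)^{-1}\1$. The matrices
$L_\kappa\pm\frac\theta2\1\1^{\sf T}$ are triangular with diagonal entries
$Nk_j\pm\theta/2$. The determinant formula for perturbations of rank one gives
\begin{equation}
\frac{1+\theta m(k)/2}{1-\theta m(k)/2}
=\prod_{j=1}^N\frac{k-k_j+\theta/2N}{k-k_j-\theta/2N}.
\label{product}
\end{equation}
For $\kappa=0$ the product is $(k+\theta/2)/(k-\theta/2)$. Restrict $k$ to a
large circle whose radius depends only on $R$ and $\theta$. Since
$\sum_j|k_j-k_j^0|\le R$, the logarithm of (\ref{product}) is then
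$$
\log\frac{k+\theta/2}{k-\theta/2}+\frac\theta N\,\psi(k)+O(N^{-2}),\qquad
\psi(k)=\sum_j\Big(\frac1{k-k_j}-\frac1{k-k_j^0}\Big)=O(1).
$$
Solving for $m$ gives
$m(k)=k^{-1}+N^{-1}(1-\theta^2/4k^2)\psi(k)+O(N^{-2})$. The coefficient of
$k^{-5}$ is $I(\kappa)/N$ on the left and $J(\kappa)/N+O(N^{-2})$ on the right.
\qed

\section{Proofs of Results}

\subsection{Proof of Theorem \ref{thm:unique}}

Let $\cK_R$ be the closure of $\wp_R$ in $L^2(\mu)$, and let $F\in\wp_R$. By
Lemma \ref{lem:moment} (iii), the functions $G$ of Lemma \ref{lem:invariant}
(i) converge in $L^r(\mu)$ as $\delta\to0$. The limit $H_1F$ lies in $\cK_R$
and in every $L^r(\mu)$, $r<\infty$. By (\ref{formconv}) and (\ref{bernstein}),
\begin{equation}
(G,H_1F)=\cE(G,F)\quad(G\in\wp_\cS),\qquad \|H_1F\|\le\Lambda_R\|F\| .
\label{H1}
\end{equation}
Thus $H_1$ is a nonnegative symmetric operator on $\wp_\infty$, and it extends
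to a bounded self-adjoint operator from $\cK_R$ to itself. Consequently
$(1+H_1)\wp_R$ is dense in $\cK_R$, and $(1+H_1)\wp_\infty$ is dense in
$L^2(\mu)$. Hence $H_1$ is essentially self-adjoint. Call its closure $H$. Each
$\cK_R$ reduces both $H$ and $Q$.

The product rule (\ref{leibniz}) and the bound of Lemma \ref{lem:invariant}
(ii) pass to the limit. Therefore the map
$(f_1,\dots,f_m)\mapsto\prod_i\st{f_i}$, defined for $\hat f_i\in C_c^\infty$,
is continuous from the Schwartz topology to the graph norm of $H$. It extends
to $\cS^m$, so $\wp_\cS$ lies in the domain of $H$ and the identity in
(\ref{H1}) holds on $\wp_\cS$. Since $C_c^\infty$ is dense in $\cS$, the graph
closure of $\wp$ contains $\wp_\infty$. This proves (i).

For $F_N\in L^2(\mu_N)$ and $F\in L^2(\mu)$, write $F_N\Rightarrow F$ if
$$
\inf_{G\in\wp_\infty}\Big\{\limsup_N\|F_N-G\|_N+\|F-G\|\Big\}=0 .
$$
Inner products converge along such sequences. Let $F\in\wp_R$. By Lemma
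\ref{lem:invariant} (i), (\ref{bernstein}) and induction,
$H_N^kF\Rightarrow H^kF$, with approximants in $\wp_R$. Moreover $Q_N=Q$ on
$\wp_R$. The Weierstrass approximation theorem now gives
\begin{equation}
\phi(Q_N,H_N)F\Rightarrow\phi(Q,H)F,\qquad F\in\wp_\infty,\quad \phi\in C(\R^2).
\label{calculus}
\end{equation}

As $e^{-tH_N}$ is a contraction, $F_N\Rightarrow F$ implies
$e^{-tH_N}F_N\Rightarrow T_tF$. By (S.I) and Lemma \ref{lem:moment}, it also
implies $gF_N\Rightarrow gF$ for bounded continuous $g$ on $\mM$. Hence, for
such $g_0,\dots,g_m$,
$$
(1,g_0e^{-t_1H_N}g_1\cdots e^{-t_mH_N}g_m)_N\to
(1,g_0T_{t_1}g_1\cdots T_{t_m}g_m).
$$
In particular $T_t$ preserves positivity. Since $T_t1=1$, (ii) follows.

In (iii), every $\Xi(t)$ has law $\mu$, so the martingale property extends from
$\wp$ to the domain of $H$ by (i). For $F\in\cK_R$ put
$Y_F(t)=\E[F(\Xi(s+t))\mid\mathcal F_s]$, where $(\mathcal F_s)$ is the
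filtration. Then $Y_F(t)=F(\Xi(s))-\int_0^tY_{HF}(t')dt'$. After $k$ iterations
the remainder has $L^2$ norm at most $(\Lambda_Rt)^k\|F\|/k!$. Hence
$Y_F(t)=T_tF(\Xi(s))$. This extends to all $F\in L^2(\mu)$ by density. \qed

\subsection{Proof of (i) of Theorem \ref{thm:spec}}

Fix $F\in\wp_R$ and write $F=\sum_\kappa F_\kappa P_\kappa/\|P_\kappa\|_N$
under $\mu_N$. Put
$$
\sigma_N=\sum_\kappa I(\kappa)|F_\kappa|^2\,\delta_{E_\kappa}.
$$
These measures are uniformly bounded and carried by $[0,\Lambda_R]$. The main
step is the next lemma.

\begin{lem}\label{lem:ac}
Every weak limit point of $(\sigma_N)$ is absolutely continuous.
\end{lem}

\noindent{\it Proof.}
Put $u=\nabla F$ and $v=N^{-1}Du=iN^{-2}D^2\iota F$. By (\ref{commute}) and
Lemma \ref{lem:dunkl} (ii), $\sigma_N$ is the spectral measure of $\vec H_N$ in
the vector $v$. Let $Y=\sum_j|u_j|$. The test functions in $F$ decrease
rapidly, so Lemmas \ref{lem:moment} and \ref{lem:dunkl} (i) give
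\begin{equation}
\|u\|+\|xu\|+\|v\|+\|Y\|_{L^4(\mu_N)}\le C .
\label{local}
\end{equation}
We shall use $\frac2\pi|x_j|\le N|z_j-1|\le|x_j|$.

We first show that $v$ is localized. By (\ref{Dz}),
$$
N(z-1)v=\Big\{\frac1ND\big(N(z-1)u\big)-(1-\theta)zu\Big\}
-\frac\theta2(z\Sigma+\Sigma z)u .
$$
The field in braces has bounded norm, by Lemma \ref{lem:dunkl} (i) and
(\ref{local}). Each component of the last term is at most $\theta Y$ in
modulus. For $L\ge1$ let $v^L=(v_j\1(|x_j|\le L))_j$. Lemma \ref{lem:moment}
(ii) gives
\begin{equation}
\|v-v^L\|^2\le\frac C{L^2}
+C\int Y^2\sum_{j:|x_j|>L}x_j^{-2}\,d\mu_N\le\frac CL .
\label{tail}
\end{equation}

Next, (\ref{Hz}) and $[\vec H_N,\cV]=0$ imply
$e^{it\vec H_N}z=z\,e^{it\vec H_N}e^{it\cV/N}$. Therefore
$$
e^{it\vec H_N}(e^{it\cV/N}-1)u
=e^{it\vec H_N}(z-1)u-(z-1)e^{it\vec H_N}e^{it\cV/N}u .
$$
Pairing with $v^L$ and multiplying by $N$, we obtain
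$$
\big|\big(v^L,e^{it\vec H_N}N(e^{it\cV/N}-1)u\big)\big|
\le\|v^L\|\,\|xu\|+\|xv^L\|\,\|u\|\le CL .
$$
The operator $\cV$ is bounded uniformly in $N$ on fields of degree at most
$RN$. Also $\|\Sigma u\|\le\sqrt N\|Y\|_N$, so $\|\cV u-v\|\le CN^{-1/2}$. For
fixed $t$ it follows that $\|N(e^{it\cV/N}-1)u-itv\|\to0$. Hence
\begin{equation}
\limsup_{N\to\infty}\big|(v^L,e^{it\vec H_N}v)\big|\le CL/|t| .
\label{decay}
\end{equation}

Suppose $\sigma_N\to\sigma$ along a subsequence. Let $\sigma_N^L$ be the complex
measure with Fourier transform $(v^L,e^{it\vec H_N}v)$. It is carried by
$[0,\Lambda_R]$, and along a further subsequence it converges to a measure
$\sigma^L$. By (\ref{decay}) the Fourier transform of $\sigma^L$ is square
integrable, so $\sigma^L$ is absolutely continuous. By (\ref{tail}) the total
variation of $\sigma-\sigma^L$ is at most $CL^{-1/2}$. Letting $L\to\infty$
proves the lemma. \qed
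\vskip 3mm

Put $\eta(q)=\dist(q,\frac12\Z)$, and let $\sigma$ be a limit point of
$(\sigma_N)$. By (\ref{half}) and Lemma \ref{lem:dunkl} (ii), we have
$\eta(q_\kappa)^2\le CI(\kappa)+C'/N$. With (\ref{calculus}) this gives, for
continuous $\phi\ge0$,
$$
\big(\eta(Q)F,\phi(H)\eta(Q)F\big)\le C\int\phi\,d\sigma .
$$
So $\eta(Q)F$ lies in the absolutely continuous subspace of $H$, for every
$F\in\wp_\infty$. These vectors are dense in the orthogonal complement of
$\ker\eta(Q)$. That kernel is spanned by eigenvectors of $Q$, and by (S.II) it
consists of the constants. \qed

\subsection{Proof of Theorem \ref{thm:corr}}

For a partition $\lambda$ of $n\ge1$ put
$w_N(\lambda)=\alpha nM_n(\lambda)\cN_N(\lambda)$. By (\ref{norm}) and
(\ref{Mn}), this is the squared norm in $L^2(\mu_N)$ of the component of $p_n$
along $P_\lambda$. Suppose $\supp\hat f\subset(-R,R)$. By (\ref{poisson}), the
part in $\{q>0\}$ of the spectral measure of $(Q_N,H_N)$ in $\st{f}$ is
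\begin{equation}
\frac1{4\pi^2N^2}\sum_{n\ge1}|\hat f(n/N)|^2
\sum_{|\lambda|=n}w_N(\lambda)\,\delta_{(n/N,E_\lambda)} .
\label{finite}
\end{equation}
The part in $\{q<0\}$ is obtained by complex conjugation, and the term $n=0$ is
the mean. Choosing $\hat f\ge1$ on a given interval and using Lemma
\ref{lem:moment}, we see that for every $R$
\begin{equation}
\sum_{1\le|\lambda|\le RN}w_N(\lambda)\le CN^2 .
\label{mass}
\end{equation}

For $\beta>2$ the factor $\cN_N(\lambda)$ is unbounded when $\lambda_1'$ is
close to $N$. The following lemma, proved in Section 5, shows that such
diagrams carry no mass in the limit.

\begin{lem}\label{lem:long}
For every $R\ge1$,
$$
\lim_{\varepsilon\to0}\limsup_{N\to\infty}\frac1{N^2}
\sum_{|\lambda|\le RN,\ \lambda_1'\ge(1-\varepsilon)N}w_N(\lambda)=0 .
$$
\end{lem}

Let $q=|\lambda|/N\le R$ and $\omega_\lambda=(a,b)$. The numbers of Section 3.2
are $A_i=qa_i$ and $B_j=qb_j$, so (\ref{energy}) gives
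$E_\lambda=E(q,\omega_\lambda)+O(1/N)$. On the set $qb_1\le1-\varepsilon$, the
Riemann sums that led to (\ref{riemann}) give, uniformly,
\begin{align*}
\log\cN_N(\lambda)
&=\frac{\theta-1}N\sum_{(i,j)\in\lambda}\frac1{\theta+c(i,j)/N}+O(1/N)\\
&=(\theta-1)\Big\{\sum_i\log(1+\alpha A_i)-\alpha\sum_j\log(1-B_j)\Big\}+O(1/N)\\
&=\log W(q,\omega_\lambda)+O(1/N).
\end{align*}

Insert in (\ref{finite}) a continuous cutoff in $qb_1$ that equals $1$ below
$1-2\varepsilon$ and $0$ above $1-\varepsilon$. By the weak convergence of
$M_n$ to $M$ and dominated convergence in $q$, the resulting measure converges
to the measure stated in the theorem, with the same cutoff. Now let
$\varepsilon\to0$, using Lemma \ref{lem:long} at finite $N$ and monotone
convergence in the limit. Together with (\ref{calculus}), this proves the
theorem when $\hat f$ has compact support.

For general $f\in\cS$ and $\chi\in C_c^\infty$, the vector $\chi(Q)\st{f}$ is
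the linear statistic of the function with Fourier transform $\chi\hat f$.
Letting $\chi\uparrow1$ gives the first assertion. The covariance formula
follows by polarization. \qed

\subsection{Proof of (ii) and (iii) of Theorem \ref{thm:spec}}

Let $\omega^a$ and $\omega^b$ be the points of $\Omega$ with $a_1=1$ and
$b_1=1$, respectively. We claim that both lie in $\supp M$ and that neither is
an atom. By transposition it is enough to consider $\omega^b$.

If $\omega^b\notin\supp M$, there is $b<1$ such that $b_1\le b$ on $\supp M$.
Take $b<b'<1$. The generating function in (\ref{column}) is then bounded on
$\supp M$ at $t=1/\theta b'$. Thus $0\le e_n\le C(\theta b')^n$ there, which
contradicts the first identity in (\ref{column}). Moreover $e_n(\omega^b)$ is
of order $\theta^nn^{\alpha-1}$, so the same identity gives
$M(\{\omega^b\})\le Cn^{-\alpha}$ for every $n$. The claim is proved.

\vskip 2mm
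\noindent{\it Proof of (ii).} \
Put $\pi_2(\omega)=\sum a_i^2-\theta\sum b_j^2$. This continuous function
attains its maximum $1$ only at $\omega^a$. By the claim, for each
$\delta\in(0,1)$ there are infinitely many disjoint Borel sets
$\Delta_k\subset[1-\delta,1]$ with $M(\pi_2\in\Delta_k)>0$. Let $f$ be a
Gaussian function and put
$$
F_k=\1\Big(Q>0,\ \frac{2H-\theta Q}{Q^2}\in\Delta_k\Big)\st{f}.
$$
These vectors generate mutually orthogonal cyclic subspaces for $H$.

If $\pi_2(\omega)\ge1-\delta$, then $b_1\le\delta$. So $W(q,\omega)>0$ for
$q<1/\delta$, and $q\mapsto E(q,\omega)$ is smooth and increasing with
$E(q,\omega)\ge\theta q/2$. By Theorem \ref{thm:corr}, Lebesgue measure on
$(0,\theta/2\delta)$ is absolutely continuous with respect to the spectral
measure of each $F_k$. Since $\delta$ is arbitrary, $H$ has infinite
multiplicity almost everywhere on $(0,\infty)$. With (i) and $H\ge0$, this
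proves (ii).

\vskip 2mm
\noindent{\it Proof of (iii).} \
Let $\Gamma$ be the joint spectrum. By (\ref{energy}) and (\ref{calculus}),
$\Gamma\subset\{E\ge E_*(q)\}$. Since $\omega^b\in\supp M$, Theorem
\ref{thm:corr} shows that $(q,E_*(q))\in\Gamma$ for $|q|\le1$.

We show that $\Gamma$ is closed under addition. Let $(q,E),(q',E')\in\Gamma$.
The spaces $\cK_R$ reduce $Q$ and $H$, both operators are bounded on them, and
their union is dense. So we can choose normalized approximate joint
eigenvectors $F,G\in\wp_\infty$ for these two points. Let $G_s$ be the
translate of $G$ by $s$. Then
$$
(H-E-E')(FG_s)=G_s(H-E)F+F(H-E')G_s
-\sum_j\frac{\partial F}{\partial x_j}\frac{\partial G_s}{\partial x_j}.
$$
The last sum tends to $0$ in $L^2(\mu)$ as $s\to\infty$. All factors in the
other terms lie in $L^4(\mu)$. By (S.II), their norms tend to $\|(H-E)F\|$ and
$\|(H-E')G\|$, while $\|FG_s\|\to1$. The same argument applies to $Q$, without
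the last sum. Hence $(q+q',E+E')\in\Gamma$.

Adding the points $(\pm1,0)$, we get $(q,E_*(q))\in\Gamma$ for all $q\in\R$.
Adding the points at $q$ and $-q$ gives $(0,E)\in\Gamma$ for all small $E\ge0$,
and hence for all $E\ge0$. One more addition completes the proof. \qed

\section{Proof of Lemma \ref{lem:long}}

In this section $\asymp$ means equality up to a factor bounded above and below
by positive constants that depend only on $\theta$ and $R$. We take $N$ large,
and consider only diagrams with $\lambda_1'\le N$. By (\ref{Mn}),
$$
w_N(\lambda)=\frac{|\lambda|^2\,\cN_N(\lambda)}{h(\lambda)}
\prod_{(i,j)\in\lambda\setminus\{(1,1)\}}c(i,j)^2 .
$$

\subsection{Dependence on the long columns}

Fix $1\le m\le2R$ and $1\le s\le N/4$, and a partition $\nu$ with $|\nu|\le RN$
and $\nu_1'\le N-2s$. For integers $0\le r_1\le\dots\le r_m\le s$, let
$\lambda(r)$ be the diagram whose columns are $N-r_1,\dots,N-r_m$, followed by
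the columns of $\nu$. We claim that
\begin{equation}
w_N(\lambda(r))\asymp K\prod_{j=1}^m(r_j+1)^{\alpha-1}
\prod_{i<j}(r_j-r_i+1)^{2\alpha},
\label{selberg}
\end{equation}
where $K\ge0$ does not depend on $r$. Note that $|\lambda(r)|\asymp N$.

Suppose first that $\nu$ is empty. If a box other than $(1,1)$ has content
zero, it lies in a row $i\le1+\alpha m$. It then belongs to every $\lambda(r)$,
and we take $K=0$. Otherwise, the contents in column $j$ contribute a nonzero
constant times $\theta^{2\lambda_j'}\Gamma(\lambda_j'-\alpha(j-1))^2$. Grouping
the boxes by their arm length gives the usual formula (see \cite{BO05})
$$
\frac{\theta^{2|\lambda|}}{h(\lambda)}
=\prod_{i<j}\frac{y_{ij}\,\Gamma(y_{ij}+\alpha)}{\Gamma(y_{ij}+1-\alpha)}
\prod_{j=1}^m\frac{\Gamma(\alpha)}
{\Gamma(\lambda_j'+\alpha(m-j)+\alpha)\,\Gamma(\lambda_j'+\alpha(m-j)+1)},
$$
where $y_{ij}=r_j-r_i+\alpha(j-i)$. By Stirling's formula, the factor indexed
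by $i<j$ is $\asymp(r_j-r_i+1)^{2\alpha}$. Since $3N/4\le\lambda_j'\le N$, the
remaining gamma functions and the contents together are comparable to a power
of $N$. Finally, column $j$ contributes to $\cN_N$ the factor
$$
\frac{\Gamma(N+1+\alpha(j-1))\,\Gamma(r_j+\alpha j)}
{\Gamma(N+\alpha j)\,\Gamma(r_j+1+\alpha(j-1))}
\asymp\Big(\frac{r_j+1}N\Big)^{\alpha-1}.
$$
This proves (\ref{selberg}) for empty $\nu$.

Now attach $\nu$. The contents, arms and legs of its boxes do not depend on
$r$. In the first $m$ columns, the arms in row $i$ increase by $\nu_i$. This
multiplies $h$ by
$$
\Pi(r)=\prod_{j=1}^m\ \prod_{i\le\nu_1'}\ \prod_{e=1,\theta}
\Big(1+\frac{\nu_i}{m-j+\theta(N-r_j-i)+e}\Big).
$$
Regard each $r_j$ as a real variable in $[0,s]$. We have $\sum_i\nu_i\le RN$,
and $\nu_i\le2R$ for $i>N/2$. Therefore
$$
\Big|\frac{\partial\log\Pi}{\partial r_j}\Big|
\le C\sum_{i\le N-2s}\frac{\nu_i}{(N-s-i)^2}
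\le\frac CN+\frac Cs\le\frac{C'}s .
$$
Hence $\Pi(r)\asymp\Pi(0)$, and (\ref{selberg}) follows.

\subsection{Summation}

Let $0<\delta\le1/4$ and let $s$ be large. The sum of the product in
(\ref{selberg}) over $r_m\le\delta s$ is at most
$C(\delta s+1)^{\alpha m^2}$, as we see by bounding each difference by
$\delta s$. Its sum over $r_m\le s$ is at least $C^{-1}s^{\alpha m^2}$, as we
see by restricting the $r_j$ to well separated intervals of length comparable
to $s$.

We sum over $\nu$ and apply (\ref{mass}) with $3R$ in place of $R$. Writing
$r_j=N-\lambda_j'$ for an arbitrary diagram, we obtain, for
$1/\delta\le s\le N/4$ with $s$ large,
\begin{equation}
\sum\big\{w_N(\lambda):\ |\lambda|\le RN,\ r_m\le\delta s,\ r_{m+1}\ge2s\big\}
\le C\delta^\alpha N^2 .
\label{gap}
\end{equation}

If $|\lambda|\le RN$, at most $2R$ of the $r_j$ lie in $[0,N/2]$. Put
$k_0=\lfloor2R\rfloor+1$ and $s_k=\delta^{2k}N$. The intervals
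$(\delta s_k,2s_k)$, $1\le k\le k_0$, are disjoint and contained in $[0,N/2]$,
so one of them contains no $r_j$. If in addition $r_1\le\delta^{2k_0+1}N$, then
$\lambda$ occurs in (\ref{gap}) with $s=s_k$, for some $k\le k_0$ and some
$1\le m\le2R$. The total weight of these diagrams is therefore at most
$C\delta^\alpha N^2$ for large $N$, where $C$ does not depend on $\delta$.
Taking $\varepsilon=\delta^{2k_0+1}$ and letting $\delta\to0$ proves the lemma.
\qed

\end{document}
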